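\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{dfn}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\XX}{\mathcal X_\lambda}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}

\title[Siegel singularities and neighborhoods]{Siegel singularities and neighborhoods of compact manifolds: equivalence in any dimension, analytic classification in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that classifying germs of holomorphic foliations of $(\C^n,0)$ with generic spectrum in the Siegel domain is the same problem as classifying neighborhoods of a compact complex manifold of dimension $n-2$. No small divisor condition is needed. In dimension three, Siegel foliations, saddle germs of $(\C^2,0)$ and neighborhoods of elliptic curves with zero self-intersection have the same moduli, as expected by Loray, Touzet and Voronin. We then give the complete analytic classification of the resonant vector fields of $(\C^3,0)$ whose eigenvalues surround the origin, and of all resonant saddles.
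\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and results}

Let $\lambda\in\C^n$, $n\ge3$, be a \emph{Siegel spectrum}: the origin lies in the convex hull of the $\lambda_i$, but on none of the segments $[\lambda_i,\lambda_j]$. This is the generic situation in the Siegel domain. Set $\Lambda=\sum\lambda_ix_i\partial_{x_i}$, and let $\XX$ be the set of germs of holomorphic vector fields
$$X=\Lambda+O(|x|^2)\quad\text{at }0\in\C^n.$$
Two of them are \emph{conjugate} if $h_*X=X'$ for a germ of biholomorphism $h$. They are \emph{orbitally equivalent} if $h_*(fX)=X'$ with $f(0)=1$. We add the word \emph{strictly} when $h$ is tangent to the identity.

\subsection{Some historical background}
The theory of saddle foliations in the plane rests on three results. A saddle is determined by its holonomy (Mattei and Moussu \cite{MM}). Every holonomy occurs (Martinet and Ramis \cite{MR}, P\'erez-Marco and Yoccoz \cite{PY}). Finally, resonant saddles are classified by finitely many germs of one variable \cite{MR}.

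The first result was extended to Siegel spectra in $\C^3$ by Elizarov and Ilyashenko \cite{EI}; see also \cite{Reis,Chaves}. Concerning the third, \'Ecalle \cite{Ec} attached resurgent invariants to resonant germs in any dimension. Sectorial normalization and classification of one-resonant germs were studied by Stolovitch, Braaksma and Chatal \cite{St,BS,CS}, under extra hypotheses on the spectrum and the normal form. The simplest semi-hyperbolic maps of $(\C^2,0)$ were classified by Shaikhullina and Voronin \cite{SV}.

Arnold \cite{Ar} observed that a Siegel singularity of $\C^3$ produces neighborhoods of elliptic curves with zero self-intersection, and this led him to study such neighborhoods. When the normal bundle is torsion and the Ueda type \cite{Ue} is finite, their formal classification is in \cite{LTT}. Loray, Touzet and Voronin \cite{LTV} discovered that the curve can then be removed and replaced by a cycle of rational curves, whose neighborhood is the analytic invariant. They prove this for the formal class of Serre's example, and describe the modifications required for the other classes. In \cite[\S1.7]{LTV} they expect resonant saddles of $(\C^2,0)$, and foliations of $(\C^3,0)$ with generic spectrum, to have the same classification.

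We prove this. More generally, we show that the passage from singularities to neighborhoods is reversible, in every dimension and without any small divisor condition.

\subsection{The neighborhood of a singular point}
Set
$$S=\{x:\ 0\in\mathrm{conv}(\lambda_i:x_i\ne0)\},\qquad \Sigma=\Big\{x\neq0:\ \sum\lambda_i|x_i|^2=0\Big\}.$$
The linear flow gives a diffeomorphism $\Sigma\times\C\to S$ \cite{CKP}. The quotient of the projectivization $\PP S$ by this flow is a connected compact complex manifold $N\simeq\PP\Sigma$ of dimension $n-2$, introduced by L\'opez de Medrano and Verjovsky \cite{LV} (see also \cite{Me,Se}). It is an elliptic curve for $n=3$ and a Hopf surface for $n=4$; Calabi--Eckmann manifolds occur for larger $n$. The map $\PP S\to N$ is a principal $\C$-bundle, and $\OO(1)$ descends to a line bundle $L$ on $N$.

A \emph{neighborhood} of $N$ will be a germ $U$ of complex manifold containing $N$ as a hypersurface, together with an identification of the normal bundle with $L^{-1}$. Isomorphisms must induce the identity on $N$ and on $L^{-1}$. A \emph{time bundle} on $U$ is a holomorphic principal $\C$-bundle whose restriction to $N$ is isomorphic to $\PP S$.

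Let $X\in\XX$, with flow $\phi^t$, and blow up the origin. The strict transform $\tilde\Sigma=\Sigma\cup\PP\Sigma$ is a smooth manifold of real codimension two, transverse to $X$ near $\PP\Sigma$. The transverse complex structure makes it a neighborhood $U_X$ of $N$. Pulling back the standard structure by $(s,t)\mapsto\phi^t(s)$ near $t=0$, and extending by translations, makes $\tilde\Sigma\times\C$ a time bundle $P_X$ on $U_X$.

We have to exclude the spectra having a \emph{negative resonance} (Definition \ref{d:neg}). They form a locally finite union of hyperplanes in the open set of Siegel spectra, and there are none when $n=3$.

\begin{THM}\label{A}
Let $\lambda$ be a Siegel spectrum without negative resonance.
\begin{enumerate}
\item The map $X\mapsto U_X$ induces a bijection from the strict orbital classes in $\XX$ onto the isomorphism classes of all neighborhoods of $N$.
\item The map $X\mapsto(U_X,P_X)$ induces a bijection from the strict conjugacy classes in $\XX$ onto the isomorphism classes of neighborhoods with a time bundle.
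\end{enumerate}
\end{THM}

For instance, suppose that the $\lambda_i$ are independent over $\Z$ and satisfy Bruno's condition \cite{Br}. Then every embedding of $N$ with normal bundle $L^{-1}$ is linearizable. Theorems of this kind were known for elliptic curves \cite{Ar} and for Hopf manifolds (Tsuji, Stolovitch and Wu, see \cite{SW}).

\subsection{Saddles and elliptic curves}
A \emph{saddle} is a germ $F$ of biholomorphism of $(\C^2,0)$ with multipliers $0<|q|<1<|p|$. The quotient by $F$ of a neighborhood of its punctured stable curve is a germ of surface $U_F$ along $C=\C^*/q^\Z$. The normal bundle of $C$ is $N_p=(\C^*\times\C)/\langle(qx,py)\rangle$, and every line bundle of degree zero on an elliptic curve has this form.

We can write $q=e^{2i\pi\lambda_1}$ and $p=e^{2i\pi\lambda_2}$ for a Siegel spectrum $\lambda=(\lambda_1,\lambda_2,1)$, for example by taking $\re\lambda_1,\re\lambda_2<0$. Up to scaling and order, all Siegel triples arise in this way. Let $F_X$ be the holonomy of the third separatrix of $X\in\XX$.

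\begin{THM}\label{B}
The maps $X\mapsto F_X$ and $F\mapsto U_F$ induce bijections between
\begin{itemize}
\item orbital classes in $\XX$,
\item conjugacy classes of saddles with multipliers $q,p$,
\item germs of surfaces along $C$ with normal bundle $N_p$, up to isomorphisms inducing translations on $C$.
\end{itemize}
\end{THM}

\subsection{Resonant singularities: formal classification}
Let $n=3$ and assume that $\lambda$ is resonant. All integer relations are then multiples of one relation $r\cdot\lambda=0$ with $r\in\Z_{>0}^3$. Set $u=x^r$. A Poincar\'e--Dulac normal form of $X$ reads $\hat X=\sum(\lambda_i+a_i(u))x_i\partial_{x_i}$.

If $\hat Xu=0$, Bruno's condition A holds and there are no small divisors. Then $X$ is analytically normalizable \cite{Br}, and is classified by the curve $u\mapsto a(u)$ up to reparametrization.

Otherwise $\hat Xu=cu^{k+1}+\cdots$ with $c\ne0$, and we call $k$ the \emph{order} of $X$. Complete $r$ to a basis $(r,m^1,m^2)$ of $\Z^3$, and set $z=(x^{m^1},x^{m^2})$, $\omega=(m^1\cdot\lambda,m^2\cdot\lambda)$ and $\xi=u^{-k}$. Take $\nu\in\C$, $\mu\in\C^2$, and a $\C^2$-valued polynomial $Q$ of degree $<k$ with $Q(0)=0$. Define
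\begin{equation}\label{e:model}
T=-\xi+\nu\log u,\qquad \log Z=\log z+\omega\xi+Q(1/u)+\mu\log u .
\end{equation}
The \emph{model} $X_0\in\XX$ is defined by $X_0T=1$ and $X_0Z=0$. Every $X$ of order $k$ is formally conjugate to a model, which is unique up to replacing $Q(y)$ by $Q(\zeta y)$ with $\zeta^k=1$ (Lemma \ref{l:formal}). Let $G$ be the group of those $\zeta$ which fix $Q$.

\subsection{Resonant singularities: analytic classification}
A \emph{$k$-square} is a germ $V$ of smooth surface along a cycle $D=\bigcup_{a\in\Z/4k}D_a$ of smooth rational curves with $D_a^2=0$. A $k$-square with a principal $\C$-bundle is obtained by patching charts $(v_a,w_a,T_a)\in\PP^1\times(\C,0)\times\C$ through
\begin{equation}\label{e:cocycle}
(v_{a+1},w_{a+1},T_{a+1})=\big(w_a^{-1}e^{v_af_a},\ v_ae^{v_ag_a},\ T_a+v_ah_a\big),
\end{equation}
with $f_a,g_a,h_a\in\C\{v_a,w_a\}$. For $a=4k-1$, this map is followed by the action of a constant in $(\C^*)^2\times\C$, called the \emph{period}. Every such pair has this form, uniquely up to rescaling by $(\C^*)^2$ (Lemma \ref{l:square}).

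Each foliation has a generator with $Xx_3=\lambda_3x_3$ in suitable coordinates, and this generator is unique up to conjugacy (Section \ref{s:inj}). Its model will be called the model of the foliation.

\begin{THM}\label{C}
Let $X_0$ be a model of order $k$, the monomials $z_1,z_2$ being suitably ordered. For every $X$ formally conjugate to $X_0$, there is a $k$-square $V_X$ with $V_X\setminus D\simeq U_X\setminus N$, over which $P_X$ extends. Identify $k$-squares under the isomorphisms which shift the numbering by a multiple of $4k/|G|$.
\begin{enumerate}
\item Conjugacy classes in the formal class of $X_0$ correspond bijectively to $k$-squares with a principal $\C$-bundle of period $(e^{2i\pi\mu},2i\pi\nu)$.
\item If $X_0x_3=\lambda_3x_3$, orbital classes of foliations with model $X_0$ correspond bijectively to $k$-squares of period $e^{2i\pi\mu}$.
\end{enumerate}
The moduli spaces are therefore the quotients of $\C\{v,w\}^{12k}$ and $\C\{v,w\}^{8k}$ by an extension of $G$ by $(\C^*)^2$.
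\end{THM}

There is no hypothesis on the formal invariants. By Theorem \ref{B}, item (2) also classifies resonant saddles, and neighborhoods of elliptic curves with torsion normal bundle and finite Ueda type. In particular, it gives an independent proof of the classification of \cite{LTV}, for all formal classes at once.

\subsection{$\mathrm{GL}_3(\Z)$ action}
Without resonance, we obtain an analogue of the modular invariance of the classification of plane saddles \cite{PY}.

\begin{COR}\label{D}
Let $\lambda,\lambda'$ be non-resonant Siegel triples which generate the same subgroup of $\C$. Then there is a natural bijection between the strict orbital classes of $\XX$ and those of $\mathcal X_{\lambda'}$.
\end{COR}

The bijection replaces an elliptic curve by another one without changing its complement. For linearizable neighborhoods, a surgery of this kind appears in \cite{AD}.

\subsection{Concluding remarks}
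Our realization results use the Newlander--Nirenberg theorem, following Malgrange \cite{Ma} and \cite{MR,PY}. The estimates which allow this are of the kind used for smooth linearization \cite{Chap}. The cycle of rational curves is the idea of \cite{LTV}. We obtain it from H\"ormander's $L^2$ estimates instead of difference equations, which is why the formal class plays no role.

For $n\ge4$, and for non-resonant Liouville triples, we identify the classification problems with each other but give no list of invariants. Spectra with negative resonances are not treated.

\section{Preliminary remarks}

For $m\in\Z^n$, write $|m|=\sum m_i$ and $I(m)=\{i:m_i<0\}$. For $I\subset\{1,\dots,n\}$, let $\lambda^I$ be obtained from $\lambda$ by changing the signs of the $\lambda_i$ with $i\in I$.

\begin{dfn}\label{d:neg}
The set $I$ is \emph{essential} if $0\notin\mathrm{conv}(\lambda'^I)$ for every $\lambda'$ in the connected component of $\lambda$ in the set of Siegel spectra. A \emph{negative resonance} is a relation $m\cdot\lambda=\lambda_j$ with $|m|\ge1$ and $I(m)$ essential.
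\end{dfn}

A related condition appears in \cite{Chaves}. If $I(m)$ is essential, it is non-empty and
\begin{equation}\label{e:pointed}
|m\cdot\lambda|\ge c\sum|m_i|,
\end{equation}
with $c>0$ locally uniform in $\lambda$. So negative resonances define a locally finite union of hyperplanes. For $n=3$, the three coefficients of a non-zero real relation have the same strict sign. A solution of $m\cdot\lambda=\lambda_j$ with a negative entry then has $|m|\le-2$, and there is no negative resonance.

Cover $S$ by the Stein open sets $\{x_ix_jx_l\ne0\}$ it contains. Let $H^q(S,\OO)_m$ be the cohomology of the \v Cech subcomplex formed by the multiples of $x^m$.

\begin{lemma}\label{l:toric}
Assume that $|m|\ge1$ and that $I=I(m)$ is not essential. Then $H^q(S,\OO)_m=0$, unless $q=0$ and $I=\emptyset$.
\end{lemma}

\begin{proof}
Let $K_I$ be the simplicial complex of the subsets $J\subset I$ such that $\{x_j=0,\ j\in J\}$ meets $S$. Since $S$ is a toric variety, $H^q(S,\OO)_m=\tilde H^{q-1}(K_I)$ \cite[Theorem 9.1.3]{CLS}. This settles the case $I=\emptyset$.

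Let $I\ne\emptyset$. Its complement is non-empty because $|m|\ge1$. Set
$$\Gamma=\{p\in\R_{\ge0}^n:p\cdot\lambda=0\},\qquad\Gamma_I=\bigcup_{i\in I}\Gamma\cap\{p_i=0\}.$$
By the nerve lemma, $K_I$ has the homotopy type of $\Gamma_I\setminus0$. The set $S$ does not change when $\lambda$ moves in its component. We may therefore assume that $0\in\mathrm{conv}(\lambda^I)$, and even that it is an interior point.

Then there is a real relation $w\cdot\lambda=0$ with $w_i<0$ on $I$ and $w_i>0$ outside $I$. A line parallel to $w$ which meets $\Gamma$ contains exactly one point of $\Gamma_I$. So $\Gamma_I$ is homeomorphic to the projection of $\Gamma$ along $w$. This is a non-zero convex cone, which is pointed because $\Gamma\cap\R w=0$. Hence $\Gamma_I\setminus0$ is contractible.
\end{proof}

Let $L_{d,\kappa}$ be the line bundle on $N$ whose local sections are the holomorphic functions $f$, homogeneous of degree $d$, with $\Lambda f=\kappa f$. Thus $L_{d,0}=L^d$. Given a homogeneous polynomial $g$ of degree $d$, solve $(\Lambda-\kappa)f_\alpha=g$ locally over $N$. We denote by $\delta g\in H^1(N,L_{d,\kappa})$ the class of $(f_\alpha-f_\beta)$.

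\begin{lemma}\label{l:coh}
Assume that $\lambda$ has no negative resonance. Let $d\ge1$ and $\kappa\in\{0,\lambda_1,\dots,\lambda_n\}$.
\begin{enumerate}
\item If $f\in\OO(S)$ is homogeneous of degree $d$ and $(\Lambda-\kappa)f$ is a polynomial, then $f$ is a polynomial.
\item Every class in $H^1(N,L_{d,\kappa})$ has the form $\delta g$.
\item $H^2(N,L_{d,\kappa})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|m|=d$ and $m\cdot\lambda=\kappa$, then $I(m)$ is not essential, by hypothesis or by \eqref{e:pointed}. So Lemma \ref{l:toric} applies to $m$.

The monomials in the Laurent series of $f$ are holomorphic on $S$. One with a negative exponent would satisfy $m\cdot\lambda=\kappa$, contradicting Lemma \ref{l:toric}. This proves (1).

Let $\check C$ be the \v Cech complex of homogeneous functions of degree $d$. As $\PP S\to N$ is a principal $\C$-bundle, $H^\bullet(N,L_{d,\kappa})$ is the cohomology of the total complex of $\Lambda-\kappa:\check C\to\check C$. It is finite dimensional, hence a continuous representation of $(\mathbb S^1)^n$, and is the sum of its weight spaces. In weight $m$, the operator $\Lambda-\kappa$ is the scalar $m\cdot\lambda-\kappa$. This weight thus contributes only if $m\cdot\lambda=\kappa$, and it then contributes $H^q(S,\OO)_m\oplus H^{q-1}(S,\OO)_m$ in degree $q$. By Lemma \ref{l:toric}, only the classes $x^m$ and $\delta x^m$ with $m\ge0$ remain.
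\end{proof}

\section{Extension of complex structures through the singular point}

Denote by $J_0$ the standard complex structure, and by $B_\varepsilon$ the ball of radius $\varepsilon$.

\begin{lemma}\label{l:ext}
Let $X\in\XX$ be holomorphic near a compact set $K\supset B_\varepsilon$, with $\|DX\|\le M$ on $K$. Let $A$ be a smooth tensor field on an open set $\Omega\subset B_\varepsilon\setminus0$. Assume that to each $x\in\Omega$ are attached $t\in\C$ and $\sigma\ge0$ such that:
\begin{enumerate}
\item the path $\phi^{[0,t]}(x)$ lies in $K$, and $\sigma=O(e^{-c|t|})$ for a fixed $c>0$;
\item $\sigma\to0$ when $x$ tends to a point of $B_\varepsilon\setminus\Omega$;
\item the derivatives of order $\le l$ of $\phi^t_*A$ at $\phi^t(x)$ are $O(\sigma^d)$.
\end{enumerate}
If $d$ exceeds a bound depending only on $l,c,M$ and the type of $A$, then $A$ extends to a $C^l$ tensor on $B_\varepsilon$ whose $l$-jet vanishes outside $\Omega$.

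Assume moreover that $l=3$ and $A=J-J_0$, where $J$ is an integrable complex structure for which the local action $(t,x)\mapsto\phi^t(x)$ is holomorphic. Then there is a $J$-holomorphic chart $\chi(x)=x+O(|x|^2)$ at $0$, and $\chi_*X\in\XX$. If (3) holds for all $l$ and $d$, then $\chi$ is smooth, and its Taylor series is a formal conjugacy between $X$ and $\chi_*X$.
\end{lemma}

\begin{proof}
By Gronwall's lemma, the derivatives of order $\le l+1$ of $\phi^t$ at $x$, and those of its inverse, are $O(e^{M'|t|})$, with $M'$ depending only on $l$ and $M$. So the $l$-jet of $A$ at $x$ is $O(e^{M''|t|}\sigma^d)=O(\sigma^{d-M''/c})$. For large $d$, it tends to zero at the boundary of $\Omega$ in $B_\varepsilon$. By the mean value theorem, the extension by zero is $C^l$.

The integrability of $J$ and the holomorphy of the action are first order conditions on $J$. They hold on $\Omega$ by assumption, and outside $\Omega$ because $J$ and $J_0$ have the same $1$-jet there. The Newlander--Nirenberg theorem, in the version of \cite{NW}, gives a $C^2$ chart $\chi$, which is smooth if $J$ is. We may take it tangent to the identity since $J(0)=J_0$. If $J-J_0$ is flat at $0$, so is $\dbar\chi$, and the Taylor series of $\chi$ is holomorphic.
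\end{proof}

\begin{lemma}\label{l:leaves}
Let $X\in\XX$ and let $\varepsilon$ be small. Let $\mathcal D_\varepsilon$ be the set of $(s,t)\in\Sigma\times\C$ such that the path $\phi^{[0,t]}(s)$ lies in $B_{3\varepsilon}$ and ends in $B_\varepsilon$. Then $(s,t)\mapsto\phi^t(s)$ is a diffeomorphism from $\mathcal D_\varepsilon$ onto an open set $\Omega$. We have $|s|=O(e^{-c|t|})$, with $c>0$ depending only on $\lambda$. Moreover, $s\to0$ when $\phi^t(s)$ tends to a point of $B_\varepsilon\setminus\Omega$.
\end{lemma}

\begin{proof}
Follow $x(\tau)=\phi^{\tau e^{i\theta}}(s)$, for $\tau\ge0$, as long as it stays in $B_{6\varepsilon}$. Set $b_j=\re(e^{i\theta}\lambda_j)$, $p_j=|x_j|^2/|x|^2$ and $g=\sum p_jb_j$. Then
$$(\log|x|)'=g+O(\varepsilon),\qquad g'=2\sum p_j(b_j-g)^2+O(\varepsilon).$$
On $\Sigma$ we have $g=0$. We also have $\sum p_jb_j^2\ge c_0>0$ there, because the $\lambda_j$ with $p_j>0$ are never on a line through $0$. The $p_j$ move at bounded speed, so $g'\ge c_0$ on an interval $[0,\tau_0]$ depending only on $\lambda$.

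Choose $b\in[c_0\tau_0/2,c_0\tau_0]$ at distance at least $c_0\tau_0/(4n+4)$ from all the $b_j$. For small $\varepsilon$, we have $g'>0$ whenever $g=b$. Hence $g\ge b$ for $\tau\ge\tau_0$. We conclude that
\begin{itemize}
\item $x(\tau)\notin\Sigma$ for $\tau>0$;
\item $|x(\tau')|\le2|x(\tau)|$ for $\tau'\le\tau$;
\item $|s|\le Ce^{-c\tau}|x(\tau)|$.
\end{itemize}

By the second item, the paths in $\mathcal D_\varepsilon$ stay in $B_{2\varepsilon}$. So $\mathcal D_\varepsilon$, which is open, contains the limit of any of its convergent sequences in $\Sigma\times\C$ whose endpoints converge in $B_\varepsilon$. With the third item, this gives the last assertion.

The map is a local diffeomorphism by transversality. Suppose that $\phi^t(s)=\phi^{t'}(s')$. Consider the set of $\tau\in[0,1]$ such that $(s,t-\tau t')$ lies in $\mathcal D_{2\varepsilon}$ and has endpoint $\phi^{(1-\tau)t'}(s')$. It is open, closed and contains $0$, so it contains $1$. The first item then gives $t=t'$ and $s=s'$.
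\end{proof}

The two lemmas apply, with $\sigma=|s|$ and $M=\|\Lambda\|+1$, to any translation invariant tensor on $\Sigma\times\C$, transported to $\Omega$. In particular:

\begin{cor}\label{c:fill}
There is $d_0$, depending only on $\lambda$, with the following property. Let $X\in\XX$, and let $J$ be a complex structure on $\Sigma\times\C$, near $s=0$, which makes it a holomorphic principal $\C$-bundle. Transport $J$ by $\phi^t(s)$, and assume that the $3$-jet of $J-J_0$ is $O(|s|^{d_0})$ along $\Sigma$. Then there is a $J$-holomorphic chart $\chi(x)=x+O(|x|^2)$ with $\chi_*X\in\XX$. If all the derivatives of $J-J_0$ are $O(|s|^d)$ along $\Sigma$ for all $d$, then $\chi$ is smooth with holomorphic Taylor series.
\end{cor}

\section{Proof of Theorem \ref{A}}

A germ tangent to the identity lifts to the blow-up, where it induces the identity on the exceptional divisor and on its normal bundle. So the two maps of the theorem are well defined.

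\subsection{Isomorphisms of time bundles}

\begin{lemma}\label{l:conv}
Let $X,X'\in\XX$. Let $H$ be a holomorphic map from a neighborhood of $\PP\Sigma$ in the blow-up to $\C^n$. Assume that $H$ vanishes on the exceptional divisor and that $DH\cdot X=X'\circ H$. Then $H$ comes from a holomorphic germ at $0\in\C^n$.
\end{lemma}

\begin{proof}
Write $H=\sum_{d\ge1}H_d$, with $H_d$ homogeneous of degree $d$ on a cone $\{e^{t\Lambda}s:s\in\Sigma,\ |t|<\eta\}$. If $H_1,\dots,H_{d-1}$ are polynomials, the equation shows that $(\Lambda-\lambda_i)H_{d,i}$ is a polynomial. This linear differential equation extends $H_{d,i}$ to $S$, and Lemma \ref{l:coh}(1) shows that $H_{d,i}$ is a polynomial.

The $H_d$ are uniformly bounded on some small ball contained in the cone. As they have degree $d$, they are $O(R^d)$ on the unit ball for some $R$. So the series converges near $0$.
\end{proof}

An isomorphism $(U_X,P_X)\to(U_{X'},P_{X'})$ acts on $\PP S$ by a constant translation, which we may assume to be zero. Near $t=0$ it is then a map $H=x+O(|x|^2)$ as in the lemma, so it is a strict conjugacy. This proves injectivity in (2).

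\subsection{Realization of time bundles}
Let $P$ be a time bundle on a neighborhood $U$, and identify $P|_N$ with $\PP S$. We say that $P$ \emph{agrees with $P_X$ to order $d$} if there are isomorphisms $h_\alpha:P_X\to P$ over open sets covering $N$, which induce the identity on $\PP S$ and its normal bundle, and satisfy
$$h_\beta^{-1}h_\alpha(x)=x+Y_{\alpha\beta}(x)+O(|x|^{d+2}),$$
with $Y_{\alpha\beta}$ homogeneous of degree $d+1$. By local triviality, this holds for $d=1$ and $X=\Lambda$.

Assume that it holds for $d$ and $X$. The $Y_{\alpha\beta}$ commute with $\Lambda$, so they form a cocycle of $\bigoplus_iL_{d+1,\lambda_i}$. By Lemma \ref{l:coh}(2), we can write $Y_{\alpha\beta}=f_\alpha-f_\beta$, where $[\Lambda,f_\alpha]=g$ is a polynomial vector field. The map $x-f_\alpha(x)$ sends $X+g$ to $X$ modulo $O(|x|^{d+2})$. Restrict it to a local holomorphic transversal and extend it by the flows. We get local isomorphisms
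$$k_\alpha:P_{X+g}\to P_X,\qquad k_\alpha(x)=x-f_\alpha(x)+O(|x|^{d+2}).$$
The maps $h_\alpha k_\alpha$ show that $P$ agrees with $P_{X+g}$ to order $d+1$.

We can thus reach $d=d_0+5$. Patch the restrictions $h_\alpha|_{\tilde\Sigma}$ with a partition of unity, using an embedding of $P$ in a Euclidean space and a tubular retraction, and extend by equivariance. We obtain a smooth isomorphism $\Psi:P_X\to P$ which agrees with each $h_\alpha$ up to $O(|x|^d)$ in the charts of the blow-up.

The pull-back $J$ of the structure of $P$ satisfies the hypothesis of Corollary \ref{c:fill}. Let $X'=\chi_*X$. The map $\chi\circ\Psi^{-1}$ defines an isomorphism $P\to P_{X'}$ outside the divisor. Since $\chi(x)=x+O(|x|^2)$, it extends continuously by the identity. The extension is holomorphic by Riemann's theorem, and is the identity on the normal bundle. This proves (2).

\subsection{Every neighborhood carries a time bundle}
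Let $\II$ be the ideal of $N$ in $U$.

\begin{lemma}
For a suitable representative $W$ of $U$, we have $H^2(W,\II^j)=0$ for all large $j$.
\end{lemma}

\begin{proof}
The function $\psi(x)=\min_t|e^{t\Lambda}x|^2$ on $S$ defines a Hermitian metric on $L^{-1}$, and the minimum is attained on $\Sigma$. Let $x\in\Sigma$, and let $v$ be orthogonal to the three independent vectors $x$, $(\lambda_ix_i)$ and $(\bar\lambda_ix_i)$. Then $\sum\lambda_i|x_i+\epsilon v_i|^2=O(|\epsilon|^2)$, whence
$$\psi(x+\epsilon v)=|x|^2+|\epsilon v|^2+O(|\epsilon|^4).$$
So the curvature of $L$ is positive on a smooth subbundle of $TN$ of corank one.

Extend the metric to $E=\OO_U(N)$, and let $e$ be the canonical section of $E$. Multiply the metric by $\exp(a|e|^2)$ with $a$ large. The curvature $\Theta$ of $E^{-1}$ is then positive on a corank one subbundle $\mathcal H\subset TU$, over $W=\{|e|^2<\eta\}$ for some small $\eta$.

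On the total space of $E|_W$, the Levi form of the squared norm $|y|^2$ is $|y|^2\Theta+|Dy|^2$. That of $|e|^2$ is $|e|^2\Theta+|De|^2$. Hence the exhaustion $|y|^2+(\eta-|e|^2)^{-1}$ has positive Levi form on the preimage of $\mathcal H$, outside the compact set $\{y=e=0\}$. The total space is therefore strongly $2$-convex, and $H^2(E|_W,\OO)$ is finite dimensional by the Andreotti--Grauert theorem \cite{AG}. By Taylor expansion in the fibers, any finite direct sum of the groups $H^2(W,\II^j)$ injects into it.
\end{proof}

By Lemma \ref{l:coh}(3), the class of $\PP S$ in $H^1(N,\OO)$ lifts to $H^1(W,\OO/\II^j)$ for every $j$. For large $j$, it lifts further to $H^1(W,\OO)$. So $U$ carries a time bundle, and (2) gives surjectivity in (1).

\subsection{Time bundles come from time changes}
Let $X\in\XX$, and let $f$ be a holomorphic germ at $0$. Solve $X\tau_\alpha=f$ locally near $\PP\Sigma$, and let $\delta_Xf\in H^1(U_X,\OO)$ be the class of $(\tau_\alpha-\tau_\beta)$. If $f(0)=1$, this is the class of $P_{X/f}$.

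\begin{lemma}
Every class of $H^1(U_X,\OO)$ which vanishes on $N$ is $\delta_Xf$ for some $f$ with $f(0)=0$.
\end{lemma}

\begin{proof}
If $f$ is a homogeneous polynomial of degree $j$, then $\delta_Xf$ is defined in $H^1(U_X,\II^j)$, and it induces $\delta f\in H^1(N,L^j)$. By Lemma \ref{l:coh}(2) and induction, we may assume that our class comes from $H^1(U_X,\II^j)$ with $j$ large.

Write it as $(b_\beta-b_\alpha)$, with $b_\alpha$ smooth and vanishing to order $j$ on $N$. Pull back the global form $\dbar b_\alpha$ by the holomorphic map $s:\Omega\to U_X$ of Lemma \ref{l:leaves}. By Lemma \ref{l:ext}, it extends to a $\dbar$-closed $C^2$ form on the ball, whose coefficients are killed by $X$. Write this form as $\dbar w$.

Then $f=Xw$ is holomorphic and $f(0)=0$. The functions $\tau_\alpha=w-b_\alpha\circ s$ are holomorphic, also across the exceptional divisor. They satisfy $X\tau_\alpha=f$ and $\tau_\alpha-\tau_\beta=b_\beta-b_\alpha$.
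\end{proof}

If $U_X\simeq U_{X'}$, the lemma gives $f$ with $f(0)=1$ and $(U_X,P_{X/f})\simeq(U_{X'},P_{X'})$. By (2), $X/f$ and $X'$ are strictly conjugate. Theorem \ref{A} is proved.

\section{Saddles and elliptic curves}

From now on $n=3$ and $\lambda_3=1$.

\subsection{Injectivity in Theorem \ref{B}}\label{s:inj}
Each eigenvalue is separated from the two others by a line through $0$. By the stable manifold theorem, we may assume that the three coordinate planes are invariant. Divide $X$ by a unit, and multiply $x_1,x_2$ by suitable units depending on $x_3$. We get
$$X=x_3\partial_{x_3}+\sum_{i=1,2}(\lambda_i+a_i)x_i\partial_{x_i},\qquad a_i(0,0,x_3)=0 .$$
Call a vector field \emph{special} if it has a holomorphic eigenfunction $e$ with $Xe=e$ and $de(0)\neq0$. For such a field, we can take $x_3=e$ and no division is needed.

The first part of the next lemma is the theorem of \cite{EI}. We recall the argument of \cite{DL,Chaves}, since it also gives the second part.

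\begin{lemma}\label{l:inj}
Two special vector fields with conjugate holonomies are conjugate. If $U_F\simeq U_{F'}$ by an isomorphism inducing a translation on $C$, then $F$ and $F'$ are conjugate.
\end{lemma}

\begin{proof}
By path lifting, a conjugacy of the holonomies gives a conjugacy $H=(c_1x_1e^{f_1},c_2x_2e^{f_2},x_3)$ near the punctured $x_3$-axis, with $f_i=0$ on this axis. It satisfies $Xf_i=a_i'\circ H-a_i$. Write $f_i=\sum f_{i,m}(x_3)x_1^{m_1}x_2^{m_2}$.

If the coefficients of lower degree are holomorphic at $x_3=0$, so is $(x_3\partial_{x_3}+m_1\lambda_1+m_2\lambda_2)f_{i,m}$. There is no relation $m_1\lambda_1+m_2\lambda_2+m_3=0$ with $m_1,m_2\ge0>m_3$. So $f_{i,m}$ is holomorphic at $0$ too. By the maximum principle, the series converges on a polydisc.

Similarly, write $F=(qxe^{a_1},pye^{a_2})$ with $a_i(x,0)=0$. This is achieved by straightening the invariant curves, and linearizing $F$ and its normal derivative along the stable one. The isomorphism lifts to a conjugacy $H=(c_1xe^{f_1},c_2ye^{f_2})$ near the punctured $x$-axis, with $f_i=\sum_{j\ge1}f_{i,j}(x)y^j$ and $f_i\circ F-f_i=a_i'\circ H-a_i$.

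By induction, $p^jf_{i,j}(qx)-f_{i,j}(x)$ is holomorphic at $0$. So is $f_{i,j}$, because $|p^jq^l|>1$ for $l<0$. We conclude as before.
\end{proof}

\subsection{Surjectivity in Theorem \ref{B}}
Both maps being injective, it suffices to show that their composition is onto. Let $U$ be a germ of surface along $C$ with normal bundle $N_p$. By \cite[Lemma 2.1]{LTV}, it is the quotient of a neighborhood of $\{y=0\}$ in $\C^*\times\C$ by a biholomorphism. After rescaling $y$ by a unit, this map reads $(qxe^{A_1},pye^{A_2})$ with $A_i=O(y)$.

Conjugating by $(xe^{f_1(x)y^j},ye^{f_2(x)y^j})$, we can change the coefficients of $y^j$ in $A_1,A_2$ at will, except for the monomials $x^ly^j$ with $q^lp^j=1$. These exist only if $\lambda$ is resonant, and they are then the restrictions to $x_3=1$ of positive powers of $u$. Consider
$$Y=\Lambda+\sum_{i=1,2}a_i(u)x_i\partial_{x_i},\qquad a_i\in u\,\C[u],$$
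with $Y=\Lambda$ in the non-resonant case. Its holonomy $F_Y$ is the time $2i\pi$ map on $\{x_3=1\}$. Adding $cu^j$ to $a_i$ multiplies the $i$-th component of $F_Y$ by $e^{2i\pi cu^j}$, up to terms of higher order.

By induction, for any $d$ we can therefore choose $Y$ so that the two maps agree modulo $y^d$. With a cut-off function, we get a diffeomorphism $\Psi:U_{F_Y}\to U$ whose $\dbar$ vanishes to order $d-1$ along $C$.

Let $\Omega=\{x\in B_\varepsilon:x_1x_3\ne0\}$. For $x\in\Omega$, choose $t$ such that $x_3e^t=1$ and $|q|<|x_1e^{\lambda_1t}|\le1$. Then $\re t$ and $\re(\lambda_1t)$ are positive, and $|t|$ is comparable to $-\log|x_1x_3|$. Since $-\lambda_2$ is a positive combination of $\lambda_1$ and $1$, we have $\re(\lambda_2t)\le-c|t|$.

In the resonant case, $|ut|$ is uniformly small and $Yu=O(u^2)$. So, on $[0,t]$, the flow of $Y$ differs from the linear flow by factors close to $1$. In all cases, $\phi^t(x)$ lies in $\{x_3=1\}$ at distance $\sigma\le2\varepsilon e^{-c|t|}$ from a fixed compact annulus of the $x_1$-axis. Its class defines a holomorphic submersion $\pi:\Omega\to U_{F_Y}$ which is killed by $Y$.

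Let $J$ be the pull-back of the complex structure by the local diffeomorphism
$$(\Psi\circ\pi,x_3):\Omega\to U\times\C^*.$$
The flow of $Y$ is $J$-holomorphic, since it becomes that of $x_3\partial_{x_3}$. The paths above stay in the polydisc of radius $2$, and where $u$ is as small as we wish. There $\|DY\|$ is bounded in terms of $\lambda$ and the $a_i'(0)$, hence independently of $d$. For large $d$, Lemma \ref{l:ext} gives $X=\chi_*Y\in\XX$.

The function $x_3$ is $J$-holomorphic, and $J=J_0$ on the coordinate planes. So the holonomy of $X$ is that of $Y$, acting on a transversal $\{x_3=\mathrm{const}\}$ equipped with $J$. The map $\Psi\circ\pi$ identifies the corresponding germ of surface with $U$. Theorem \ref{B} is proved.

\subsection{Proof of Corollary \ref{D}}
Here $L$ is not torsion. Every neighborhood of $N$ is formally linear \cite{Ar}, and in a unique way because $H^0(N,L^d)=0$ for $d\ge1$. By Borel's lemma and the Newlander--Nirenberg theorem, neighborhoods up to isomorphism are thus the complex structures on $U_\Lambda$ which are infinitely tangent to the linear one along $N$, up to diffeomorphisms infinitely tangent to the identity.

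Write $\lambda'=A\lambda$ with $A\in\mathrm{GL}_3(\Z)$. The monomial map $x\mapsto x^A$ conjugates $\Lambda$ to $\Lambda'$ on $S=(\C^*)^3$. It induces an isomorphism between the leaf spaces, which are the complements of the zero sections in $L^{-1}$ and $L'^{-1}$.

The flat norm of $L^{-1}$ is $\prod|x_i|^{p_i}$, where $p\cdot\lambda=0$ and $\sum p_i=1$. It is therefore sent to a power of the flat norm of $L'^{-1}$. Changing the signs of $A$ and $\lambda'$, which does not affect the foliations, we may assume that this power is positive.

We get an isomorphism $U_\Lambda\setminus N\simeq U_{\Lambda'}\setminus N'$ which is linear in logarithmic coordinates. Its derivatives, and those of its inverse, have polynomial growth, so it preserves infinite tangency. We conclude by Theorem \ref{A}. \qed

\section{Analytic classification in the resonant case}

\subsection{Formal models}

\begin{lemma}\label{l:formal}
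Every $X$ of order $k$ is formally conjugate to a model. A formal conjugacy $h$ between two models converges, and $T'\circ h-T$ and $\log Z'\circ h-\log Z$ are constant. Moreover $u\circ h=\zeta u+O(u^{k+1})$ with $\zeta^k=1$, and $\nu'=\nu$, $\mu'=\mu$, $Q'(y/\zeta)=Q(y)$.
\end{lemma}

\begin{proof}
The formal maps commuting with $\Lambda$ are those of the form $u\mapsto ug_0(u)$, $z_j\mapsto z_jg_j(u)$, where the $g_j$ are units. Starting from a normal form $\hat X$, choose $g_0$ so that $du/\hat Xu$ becomes $dT$. Then choose $g_1,g_2$ to remove the holomorphic part of $(\hat X\log z)\,dT$. This gives \eqref{e:model}.

A conjugacy between models commutes with their semisimple part $\Lambda$, and preserves $k$. The two differences in the statement are thus Laurent series in $u$ plus multiples of $\log u$. They are killed by $X_0$, so they are constant. The relations between the invariants follow by comparing polar parts. Convergence follows from the implicit function theorem.
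\end{proof}

Fix a model $X_0$ and a large integer $K$. We say that $X$ is \emph{prepared} if it is conjugate to $X_0$ by a formal map $x+O(|x|^K)$. Any vector field of the formal class becomes prepared after a polynomial change of coordinates.

\subsection{Squares}

\begin{lemma}\label{l:square}
Every $k$-square with a principal $\C$-bundle has an atlas \eqref{e:cocycle}. This atlas is unique up to a simultaneous rescaling by $(\C^*)^2$ and a common translation of the $T_a$.
\end{lemma}

\begin{proof}
A neighborhood of $D_a$ is a product $\PP^1\times\text{disc}$ \cite{Sa}, and the bundle is trivial on it. Choose coordinates in which $D_a$, $D_{a+1}$, $D_{a-1}$ are $\{w_a=0\}$, $\{v_a=0\}$, $\{v_a=\infty\}$. They are unique up to
\begin{equation}\label{e:gauge}
(v,w,T)\mapsto(v\alpha(w),\,w\beta(w),\,T+\gamma(w)),\qquad\alpha(0)\beta(0)\ne0 .
\end{equation}
The transition from chart $a$ to chart $a+1$ reads $(w^{-1}A,vB,T+E)$, with $A,B$ units. Constant changes make $(A,B,E)=(1,1,0)$ at the origin for all corners but the last. There we factor out the period.

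There is then a unique change \eqref{e:gauge} of chart $a$, with $(\alpha,\beta,\gamma)(0)=(1,1,0)$, which makes $(A,B,E)=(1,1,0)$ along $v_a=0$. A change of this kind in chart $a+1$ preserves this condition.
\end{proof}

We write $(v_a,w_a)$ as $(Z_1,Z_2)$, $(Z_2^{-1},Z_1)$, $(Z_1^{-1},Z_2^{-1})$ or $(Z_2,Z_1^{-1})$, according to $a$ modulo $4$. This defines coordinates $Z_{(a)}$ in chart $a$. The transitions become
\begin{equation}\label{e:theta}
(\log Z_{(a+1)},T_{a+1})=(\log Z_{(a)},T_a)+\vartheta_a,
\end{equation}
with $\vartheta_a$ holomorphic and zero at the corner, apart from the period.

The divisors of the two components of $Z_{(a)}$ patch together and define two line bundles. The period is the class, in $H^1(D,\C^*)^2\times H^1(D,\C)$, of the restrictions to $D$ of these two bundles and of the $\C$-bundle.

\subsection{Construction of $V_X$}
On $\Sigma$, the vector $(|x_i|^2)$ is proportional to $r$. So $(\arg z,u)$ are coordinates on $\Sigma$, and $\log|z|$ is an affine function of $\log|u|$. Hence
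$$\ell:=(\log|Z_1|,\log|Z_2|)=\re(\omega\xi)+o(|\xi|)$$
depends only on $u$, and the differential of the remainder with respect to $\xi$ tends to zero.

The map $\xi\mapsto\re(\omega\xi)$ is an $\R$-linear isomorphism onto $\R^2$. Far out in any sector of opening $<\pi$, $\ell$ is therefore a bi-Lipschitz function of $\xi$, and $Z$ is a holomorphic chart of $U_{X_0}\setminus N$ onto a tube. When $u$ turns once around $0$, the direction of $\ell$ turns $k$ times and $(Z,T)$ becomes $(e^{2i\pi\mu}Z,T+2i\pi\nu)$.

Let $(V_0,P_0)$ be the pair with $f_a=g_a=h_a=0$ and period $(e^{2i\pi\mu},2i\pi\nu)$. For one of the two orders of $z_1,z_2$, the coordinates $(Z(s),T(s)+t)$ identify $P_{X_0}$ over $\Sigma$ with $P_0$ over $V_0\setminus D$, as germs.

Let $W$ be the blow-up of $V_0$ at its corners, let $\Delta$ be the preimage of $D$, and set $\rho=|\ell|$. The following lemma is proved in Section \ref{s:sect}.

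\begin{lemma}[Sectorial coordinates]\label{l:sect}
Let $J$ be a structure of holomorphic principal $\C$-bundle on the smooth bundle $P_0\to W\setminus\Delta$. Assume that the $4$-jet of $J-J_0$ is $O(\rho^{-10})$ in the coordinates $(\log Z,T)$. Then $J$ extends to a holomorphic structure on the topological bundle $P_0\to W$ near $\Delta$. Its charts are given by
$$(\log Z_{(a)},T_a)=(\log Z,T)+\gamma_a,\qquad\gamma_a\to0\ \text{ along }\Delta .$$
Contracting the exceptional curves gives a $k$-square with a $\C$-bundle of the same period as $(V_0,P_0)$.
\end{lemma}

These charts need not be normalized as in Lemma \ref{l:square}. By Riemann's theorem, a homeomorphism between two such extensions which is holomorphic outside $\Delta$ is holomorphic. In particular, the extension does not depend on the choice of the $\gamma_a$.

Let $X$ be prepared. Then $X-X_0=O(|x|^K)$, and $\rho$ is comparable to $|s|^{-k|r|}$. The derivatives of the change of coordinates between $x$ and $(\log Z,T)$ are bounded along $\Sigma$ by fixed powers of $1/|s|$. For large $K$, the lemma thus applies to the structure of $P_X$ on $\Sigma\times\C$. This defines $V_X$, and an extension $\bar P_X$ of $P_X$.

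\subsection{Proof of Theorem \ref{C}(1)}

\emph{Invariance.} A conjugacy $h$ between prepared fields $X,X'$ is the composition of a map $x+O(|x|^K)$ with an automorphism of $X_0$. For $s\in\Sigma$, we have $h(s)=\phi'^{\,t}(s')$ with $s'\in\Sigma$ and $t$ bounded. By Lemma \ref{l:formal}, the induced isomorphism $P_X\to P_{X'}$ is
$$(\log Z,T)\mapsto(\log Z,T)+\mathrm{const}+o(1),$$
composed with a shift of the sectors determined by some $\zeta\in G$. It extends to a homeomorphism over $W$. So it gives an isomorphism $(V_X,\bar P_X)\to(V_{X'},\bar P_{X'})$, which shifts the numbering by a multiple of $4k/|G|$. All these shifts are realized by the linear symmetries $(u,z)\mapsto(\zeta u,z)$ of $X_0$.

\emph{Injectivity.} Let $h:(V_X,\bar P_X)\to(V_{X'},\bar P_{X'})$ be an isomorphism. We may assume that it preserves the numbering. Lift it to the blow-ups. The components of $Z'_{(a)}\circ h$ and $Z_{(a)}$ have the same divisors, and $T_a'\circ h-T_a$ is holomorphic on the base. Writing $h(s,0)=(s',t)$ in $\Sigma\times\C$, we deduce that
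$$\ell(s')-\ell(s)=O(1),\qquad T(s')+t-T(s)=O(1).$$
The first estimate gives $\xi(s')-\xi(s)=O(1)$, so $|s'|=O(|s|)$. The second then shows that $t$ is bounded.

The formula $H(\phi^\tau(s))=\phi'^{\,t+\tau}(s')$, for small $\tau$, therefore defines a holomorphic map with $H(x)=O(|x|)$ which sends $X$ to $X'$. It extends by zero across the exceptional divisor. By Lemma \ref{l:conv}, it is a germ at $0\in\C^3$. The same argument applies to $h^{-1}$, so $H$ is a conjugacy.

\emph{Surjectivity.} Let $(V,P)$ be given by \eqref{e:theta}, with the period of the model. Let $\eta$ be a smooth function of $|w_a/v_a|$, equal to $1$ below $1/2$ and to $0$ above $2$. Define $\Psi:P_0\to P$ to be the identity in each chart away from the corners. Near the corner $D_a\cap D_{a+1}$, define it by
\begin{equation}\label{e:Psi}
(\log Z_{(a+1)},T_{a+1})\circ\Psi=(\log Z,T)+\eta\,\vartheta_a .
\end{equation}
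On the blow-ups, $\Psi$ is smooth, is the identity over $\Delta$, and has invertible differential there. So it is a diffeomorphism of germs.

The pull-back $J$ of the structure of $P$ differs from $J_0$ only on the support of $d\eta$. There, all the derivatives of $J-J_0$ are $O(e^{-c\rho})$. Hence the last part of Corollary \ref{c:fill} applies to $X_0$ and $J$. Composing $\chi$ with a holomorphic map, we may assume that $\chi(x)=x+O(|x|^K)$.

Then $X=\chi_*X_0$ is prepared. The isomorphism $(P_0,J)\to P_X$ induced by $\chi$ is the identity plus $o(1)$ in the coordinates $(\log Z,T)$. So $\chi\circ\Psi^{-1}$ extends continuously over $\Delta$, and $(V_X,\bar P_X)\simeq(V,P)$. \qed

\subsection{Proof of Theorem \ref{C}(2)}
By Lemma \ref{l:inj}, orbital classes are the same as conjugacy classes of special vector fields. Write $x_3=u^{c_0}z^c$ with $c\in\Z^2$, so that $c\cdot\omega=1$. By \eqref{e:model},
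$$\log x_3=c\cdot\log Z+T-c\cdot Q(1/u)+(c_0-c\cdot\mu-\nu)\log u .$$
A formal eigenfunction of $X_0$ with eigenvalue $1$ has the form $x_3g(u)$. If $g(0)\neq0$, the formula shows that $g$ is constant and that $x_3=Z^ce^T$. So the model of a special field satisfies $X_0x_3=x_3$. Moreover, a prepared special field has an eigenfunction $e=x_3+O(|x|^K)$. In the charts of Lemma \ref{l:sect}, we may then choose $T_a$ so that $e=Z_{(a)}^c\exp T_a$.

Let $X,X'$ be prepared and special, and let $h:V_X\to V_{X'}$ preserve the numbering. The ratios $(Z'_{(a)}\circ h)/Z_{(a)}$ patch together on $\Delta$ as holomorphic functions, so they are constant there. Write them as this constant times $e^{\epsilon_a}$, with $\epsilon_a=0$ on $\Delta$.

The formulas $T'_a\circ h=T_a-c\cdot\epsilon_a$ define local lifts of $h$ to the bundles. All of them pull back $e'$ to the same multiple of $e$. Two of them thus differ by an element of $2i\pi\Z$, which is zero, as one sees on $\Delta$. So $h$ lifts globally, and $X,X'$ are conjugate by (1).

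Conversely, given $V$, choose the last component of each $\vartheta_a$ so that \eqref{e:theta} preserves $c\cdot\log Z+T$. Then \eqref{e:Psi} preserves it too. So $x_3=Z^ce^T$ is $J$-holomorphic, and the vector field constructed above is special. \qed

\section{Sectorial coordinates}\label{s:sect}

We prove Lemma \ref{l:sect}, writing also $J$ for the structure of the base.

\subsection{Solving the $\dbar$ equation}
The three components of $\dbar_J(\log Z,T)$ are $\dbar$-closed $(0,1)$-forms on the base. They are $O(\rho^{-10})$ together with their first derivatives. Let $\alpha$ be one of them.

Fix $a$. The curve $D_a$ corresponds to a half-axis of the $\ell$-plane. Let $b_1,b_2$ be linear forms in $\ell$ such that $\{b_1,b_2>0\}$ is the cone of half-opening $80^\circ$ around this half-axis. For large $R$, consider the tube
$$\mathcal T=\{b_1>0,\ b_2>0,\ b_1b_2>R\}.$$

On $\mathcal T$, the form $\varpi=i\partial\dbar\rho^2$ differs from a flat K\"ahler form by $O(\rho^{-9})$, together with two derivatives. So it is K\"ahler for $J$, and its Ricci form is $O(\rho^{-9})$. We also have $i\partial\dbar b_j=O(\rho^{-10})$, $b_j=O(\rho)$ and $1/b_j=O(\rho)$. The weight $\psi=-\log(b_1b_2)$ therefore satisfies
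$$i\partial\dbar\psi=\sum_{j=1,2}\Big(\frac{i\,\partial b_j\wedge\dbar b_j}{b_j^2}-\frac{i\,\partial\dbar b_j}{b_j}\Big)\ \ge\ 2c\rho^{-2}\varpi$$
for some $c>0$. Hence $i\partial\dbar\psi+\mathrm{Ric}(\varpi)\ge c\rho^{-2}\varpi$. Moreover, $\rho^2-\log\log(b_1b_2/R)$ is a plurisubharmonic exhaustion of $\mathcal T$.

H\"ormander's theorem on weakly pseudoconvex K\"ahler manifolds \cite[Theorem VIII.6.5]{De} gives a solution of $\dbar\gamma=-\alpha$ with
$$\int_{\mathcal T}|\gamma|^2\,b_1b_2\ \le\ \frac1c\int_{\mathcal T}\rho^2|\alpha|^2\,b_1b_2\ <\ \infty .$$
The $L^2$ norm of $\gamma$ on unit balls thus tends to zero at infinity. Interior elliptic estimates are uniform, because $J$ is $C^4$-close to $J_0$. They show that $\gamma$ and $d\gamma$ tend to zero in the cone of half-opening $60^\circ$. Doing this for the three forms gives $\gamma_a$.

\subsection{The atlas}
Take the tube over this smaller cone, cut by a far away half-plane. Add to it the strict transform of $D_a$, and the two adjacent exceptional curves minus their intersections with the strict transforms of $D_{a\pm1}$. We obtain an open subset $O_a$ of $W$, and the $O_a$ cover $\Delta$. View $O_a$ in the toric surface obtained by blowing up the four corners of $\PP^1\times\PP^1$.

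The map $Z_{(a)}$ is $J$-holomorphic on the tube. It is injective there, because $\log Z_{(a)}-\log Z$ has small differential on the universal cover, which is convex. It is obtained from $Z$ through the action of an element of $(\C^*)^2$ tending to $1$. So it extends continuously to $O_a$, by the identity on $\Delta$. By invariance of domain, it is a homeomorphism onto an open subset of the toric surface.

The transition maps between these charts are continuous, and holomorphic outside the boundary divisor. Hence they are holomorphic. The same holds for the differences $T_{a+1}-T_a$. This defines the holomorphic structure.

The curve $\Delta$ is again a cycle of smooth rational curves. Self-intersections are topological invariants, so they are alternately $-2$ and $-1$. Contracting the $(-1)$-curves gives a $k$-square. The $\C$-bundle descends, because it is trivial near each of them. Finally, the $\gamma_a$ vanish on $\Delta$. So the restrictions to $\Delta$ of the three bundles defining the period have the same transition constants as in the model. \qed

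\end{document}
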